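\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,hyperref}
\DeclareFontEncoding{OT2}{}{}
\newcommand{\Sha}{{\mbox{\fontencoding{OT2}\fontfamily{wncyr}\selectfont Sh}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\pp}{\mathfrak p}
\newcommand{\hh}{\mathfrak h}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sm}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
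\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{A sublinear bound for local-global divisibility in elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that divisibility by powers of a prime $p$ satisfies the local-global principle on every elliptic curve over every number field of degree $d$, provided $p>C(\eps)d^{3/4+\eps}$. Cassels' question on the divisibility of the Tate-Shafarevich group has a positive answer in the same range. The bounds in the literature are exponential in $d$. The proof compares two estimates for the N\'eron-Tate height of the sum of the conjugates of a point on a modular curve. One comes from interpolation determinants and the other from Kato's theorem.
\end{abstract}
\maketitle

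\section{Introduction}

Let $E$ be an elliptic curve over a number field $k$ of degree $d$ and let $p^n$ be a prime power. Dvornicich and Zannier \cite{DZ} asked whether a point of $E(k)$ which is divisible by $p^n$ over the completions of $k$ must be divisible by $p^n$ over $k$. Cassels \cite{Cassels} had earlier asked whether the elements of $\Sha(E/k)$ are divisible in $\HH^1(k,E)$.

Over $\Q$ both answers are positive for $p\ge5$ and can be negative for $p=2,3$ \cite{PRV2,Creutz}. In degree $d$ both are positive for $p>(1+3^{d/2})^2$ \cite{PRV1,CS}. This bound is inherited from the theorem of Merel and Oesterl\'e on torsion points \cite{Merel}. Finer criteria in terms of the Galois image are given in \cite{Ranieri,AP}. Creutz and Lu \cite{CL} studied the CM case and showed that for each $p\ge17$ with $p>2d+1$ there are at most finitely many counterexamples of degree $d$. They expected that for most such $p$ there are none. We show that the true bound grows more slowly than any linear function of $d$.

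Both questions are governed by the following group.

\begin{Definition}
For a finite set $S$ of places of $k$, let $\Sha^1(k,E[p^n];S)$ be the group of classes in $\HH^1(k,E[p^n])$ which are trivial at every place outside $S$.
\end{Definition}

\begin{Theorem}\label{thm:main}
For every $\eps>0$ there is a constant $C(\eps)$ with the following property. Let $E$ be an elliptic curve over a number field $k$ of degree $d$ and let $p>C(\eps)d^{3/4+\eps}$ be a prime. Then $\Sha^1(k,E[p^n];S)=0$ for all $n\ge1$ and all finite sets $S$ which omit at least one place above $p$.
\end{Theorem}

The Kummer sequence and \cite[Theorem 2.1]{Creutz} then give the following.

\begin{Corollary}
Suppose $p>C(\eps)d^{3/4+\eps}$. For all $n\ge 1$, a point of $E(k)$ which is divisible by $p^n$ over every completion of $k$ is divisible by $p^n$ over $k$, and $\Sha(E/k)\subset p^n\HH^1(k,E)$.
\end{Corollary}

When $S$ contains all places above $p$, we show that a counterexample must closely resemble the ramified CM examples of \cite{CL}.

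\begin{Theorem}\label{thm:allS}
Suppose $p>C(\eps)d^{3/4+\eps}$ and $\Sha^1(k,E[p^n];S)\ne0$ for some $n$ and some finite $S$. Then
\begin{enumerate}
\item $k$ contains $\Q(\mu_p)^+$;
\item $E$ is potentially supersingular at every place above $p$; and
\item $E$ is geometrically isogenous to a curve, over a number field of degree less than $p$, with a rational $p$-isogeny whose character is a square root of the cyclotomic character.
\end{enumerate}
\end{Theorem}

We do not exclude the curves in Theorem~\ref{thm:allS}, and we do not expect the exponent $3/4$ to be optimal. See Section~\ref{sec:examples}.

The proof runs as follows. By Section~\ref{sec:groups}, a counterexample gives a point $x$ on a modular curve of index about $p^4$. Let $D$ be the sum of the conjugates of $x$. Transcendence estimates \cite{David,GR14,GR25} show that $x$ has large height. In Section~\ref{sec:heights} we show that distinct conjugates are nearly orthogonal, so $D$ has large N\'eron-Tate height. On the other hand, Kato's theorem \cite{Kato} shows that $D$ is killed by a positive combination of Hecke operators. In Section~\ref{sec:low} we show that these two facts are incompatible when $d\le p^{4/3-\eps}$.

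Several of the ideas have earlier sources. Forms with nonzero central value are used as in \cite{Merel}. Comparing an upper bound for the height with a transcendence lower bound is the strategy of Bilu and Parent \cite{BP}. The closest precedent is Parent's conditional height bound for quadratic points on $X_0(p)$ \cite{Parent}, which uses the winding quotient and Mumford's inequality \cite{Mumford}. Our determinants and zero estimate follow the methods of Laurent \cite{Laurent} and Philippon \cite{Philippon}.

Throughout, $p$ is large, implied constants depend at most on $\eps$, and $o(1)$ refers to $p\to\infty$.

\section{Group theoretic constraints from $\HH^1_*$}\label{sec:groups}

Let $T=\Z_pe_1\oplus\Z_pe_2$, $V_n=T/p^nT$ and $M=\End(T)$. Elements of $T^\vee$ are row vectors. Let $\pp$ be the radical of the standard Iwahori order, so that $\pp^{i+2}=p\pp^i$ and
\[
\pp=\sm{p\Z_p}{\Z_p}{p\Z_p}{p\Z_p},\qquad \pp^2=\sm{p\Z_p}{p\Z_p}{p^2\Z_p}{p\Z_p},\qquad \pp^3=\sm{p^2\Z_p}{p\Z_p}{p^2\Z_p}{p^2\Z_p}.
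\]
The group $1+\pp^3$ fixes pointwise the subgroup $\Gamma_3=\langle e_1,pe_2\rangle\subset V_2$ of order $p^3$. We write $u^+(\beta)=\sm1\beta01$ and $u^-(\gamma)=\sm10\gamma1$.

For a closed subgroup $G\subset\GL_2(\Z_p)$, let $\HH^1_*(G,V_n)$ be the group of classes of cocycles $\xi$ with $\xi(g)\in(g-1)V_n$ for all $g$. If $G$ is the image of $\Gal(k)$ on the Tate module of $E$, then $\Sha^1(k,E[p^n];S)$ is inflated from $\HH^1_*(G,V_n)$ \cite[Lemma 2.2]{CL}. By \cite[Proposition 4]{Ranieri}, if $\HH^1_*(G,V_n)\ne0$ then $G$ modulo $p$ is generated by a conjugate of some $\diag(1,\lambda)$, or has order $3$, $6$, $p$ or $2p$. Restriction to a subgroup of index prime to $p$ is injective. So after an extension of $k$ of degree at most $6$ and a change of basis we are in one of two cases:
\begin{itemize}
\item the \emph{diagonal case}, where $G$ modulo $p$ is generated by $\diag(1,\lambda)$ of order $>6$;
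\item the \emph{pro-$p$ case}, where $G\subset1+\pp$.
\end{itemize}

\begin{Lemma}\label{lem:orbits}
Let $\xi$ represent a class in $\HH^1_*(G,V_n)$ and vanish on a subgroup $H$. If $T^\vee$ is spanned by vectors $\phi$ with $\phi G=\phi H$, then $\xi=0$.
\end{Lemma}

\begin{proof}
Given such a $\phi$ and $g\in G$, write $g=g'h$ with $\phi g'=\phi$ and $h\in H$. Then $\xi(g)=\xi(g')\in(g'-1)V_n$ is killed by $\phi$.
\end{proof}

\subsection{Diagonal case}
Part (1) of the next lemma is essentially in \cite{PRV2}.

\begin{Lemma}\label{lem:diag}
In the diagonal case, suppose $G$ is open and $\HH^1_*(G,V_n)\ne0$. Let $P=G\cap(1+pM)$. In a suitable basis $G=P\rtimes\langle\tau\rangle$ with $\tau=\diag(1,\lambda)$, and $P=u^-(p^c\Z_p)\,A\,u^+(p^b\Z_p)$ with $A$ diagonal. Moreover,
\begin{enumerate}
\item $b+c\ge3$;
\item no element of $P$ has eigenvalues $1$ and $\chi$ with $\chi\not\equiv1\bmod p^2$. In particular $A$ is cyclic modulo $p^2$.
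\end{enumerate}
\end{Lemma}

\begin{proof}
Lift the generator to an element $\tau$ of order prime to $p$ and diagonalize it. As $P$ is torsion free of dimension less than $p$, $\log P$ is a Lie lattice \cite{GSK}. It is the sum of its three $\tau$-eigenspaces, which gives the factorization of $P$.

Represent a nonzero class by $\xi$ with $\xi(\tau)=0$, so that $\xi(\tau g\tau^{-1})=\tau\xi(g)$. On each of the two procyclic unipotent subgroups $\xi$ is the coboundary of a vector. Averaging over $\langle\tau\rangle$, we may take this vector to be a multiple of $e_1$. After subtracting a coboundary, $\xi$ therefore vanishes on both subgroups. For $t=\diag(\alpha,\delta)\in A$, the value $\xi(t)$ is fixed by $\tau$, so it is a multiple of $(\alpha-1)e_1$. Thus $\xi|_A$ factors through the procyclic group of values of $\alpha$, and $\xi(t)=(\alpha-1)ye_1$ for a fixed $y\in\Z/p^n$. Since $A$ normalizes the lower unipotent subgroup, that subgroup fixes $\xi(t)$. Hence, for $g=u^-(\gamma)\,t\,u^+(\beta)\in P$,
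\[
\xi(g)=(\alpha-1)ye_1,\qquad \det(g-1)=(\alpha-1)(\delta-1)-\alpha\beta\gamma .
\]
Let $p^s$ be the order of $y$ and let $a$ be the minimum of $v_p(\alpha-1)$ on $A$. Since $\xi$ is neither $0$ nor the coboundary of $ye_1$, we have $s>\max(a,c)$. Evaluating at $u^+(p^b)u^-(p^c)$ gives $s\le b+c$.

We claim that no $t\in A$ satisfies both $v_p(\alpha-1)<s$ and $p^{b+c}\mid(\alpha-1)(\delta-1)$. Otherwise take $\gamma=p^c$ and choose $\beta\in p^b\Z_p$ with $\det(g-1)=0$. The primitive vector proportional to $(\alpha\gamma,1-\alpha)$ kills $(g-1)V_n$, but it does not kill $\xi(g)$. This proves the claim.

Take $t$ with $v_p(\alpha-1)=a$. The claim gives (1). Suppose there is an element as in (2), with diagonal factor $t_0=\diag(\alpha_0,\delta_0)$. Then $p^{b+c}\mid(\alpha_0-1)(\delta_0-1)$, so $v_p(\alpha_0-1)\ge s>a$. As $\alpha_0\delta_0=\chi$, we get $v_p(\delta_0-1)=1$. Multiplying $t$ by a $p$-adic power of $t_0$ makes $\delta=1$ and keeps $v_p(\alpha-1)=a$. This contradicts the claim.
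\end{proof}

\subsection{Pro-$p$ case}

\begin{Lemma}\label{lem:prop}
Suppose $G\subset1+\pp$ and $\HH^1_*(G,V_n)\ne0$. Then $G\subset1+\Z_p\pi+\pp^2$ for some $\pi\in\pp$.
\end{Lemma}

\begin{proof}
Suppose instead that $G$ surjects onto $\pp/\pp^2\simeq\F_p^2$. This is the Frattini quotient of $(1+\pp)\cap\SL_2$, so $G$ has the same commutator subgroup as $1+\pp$. Hence $G$ contains $u^+(p\Z_p)$ and $u^-(p^2\Z_p)$.

Let $G'=G\cap(1+pM)$ and $g_1=u^+(p)$. Choose $g_2\in G'$ with lower left entry of valuation $1$. Choose $g_3\in G$ with upper right entry a unit and lower left entry in $p^2\Z_p$. Multiplying $g_2$ by an element of $u^+(p\Z_p)$ and $g_3$ by an element of $u^-(p^2\Z_p)$, we may assume that both have eigenvalue $1$.

For $i=1,2$ we now have $g_i-1=px_iy_i$, where $x_1,x_2$ is a basis of $T$ and $y_1,y_2$ is a basis of $T^\vee$. So any class in $\HH^1_*(G,V_n)$ has a representative $\xi$ vanishing on the closed subgroup $H$ generated by $g_1,g_2$. If $\phi x_1$ and $\phi x_2$ are units, successive approximation using the elements $g_i^{p^j}$ gives $\phi H=\phi+pT^\vee$. By Lemma~\ref{lem:orbits}, $\xi$ vanishes on $G'$. It therefore takes values in $V_n^{G'}=V_n[p]$. Finally, $G$ is generated by $G'$ and $g_3$, and $\xi(g_3)$ lies in $(g_3-1)V_n\cap V_n[p]=(g_3-1)V_n[p]$. So $\xi$ is a coboundary.
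\end{proof}

Suppose $E$ is potentially supersingular over a $p$-adic field of ramification index $e$. It acquires good reduction after a further ramification of degree at most $6$. The valuations of the nonzero points of $E[p^2]$ in the formal group add up to that of $p^2$. Hence
\begin{equation}\label{eq:ss}
\#\Gamma\ll e\quad\text{for every subgroup $\Gamma\subset E[p^2]$ fixed pointwise by inertia.}
\end{equation}

\begin{Lemma}\label{lem:ss}
Suppose the Galois image $G$ of $E/k$ lies in $1+\Z_p\pi+\pp^2$, where $\pi$ generates $\pp$. Let $v\mid p$ be a potentially supersingular place with ramification index $o(p^2)$, and let $H\subset G$ be its decomposition group. Then $\HH^1_*(G,V_n)\to\HH^1(H,V_n)$ is injective.
\end{Lemma}

\begin{proof}
By \eqref{eq:ss}, $H$ acts nontrivially on $E[p]$, so it contains an element $h_1\notin1+\pp^2$. Likewise the subgroup $H\cap(1+\pp^2)$, which has index $p$, does not fix $\Gamma_3$. So it contains an element $h_2$ whose upper left entry is not $1$ modulo $p^2$. Put $h_{i+2}=h_i^p$. For each $\phi\in T^\vee\smallsetminus T^\vee\pp$, the vector $\phi(h_i-1)$ generates $T^\vee\pp^i/T^\vee\pp^{i+1}\simeq\F_p$. Hence $\phi H=\phi+T^\vee\pp=\phi G$, and Lemma~\ref{lem:orbits} applies.
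\end{proof}

\section{Heights on $X(p^2)$}\label{sec:heights}

Let $Y$ be a geometric component of $X(p^2)$. The map $j:Y\to\mathbb P^1$ is Galois with group $\SL_2(\Z/p^2)/\pm1$, whose order we denote by $n_0$. All points considered are non-cuspidal and non-CM. We send points to $\operatorname{Pic}^0(Y)\otimes\Q$ by subtracting $j^*(\infty)/n_0$, and write $\ip xy$ for the N\'eron-Tate pairing. Sums $\sum_v$ run over the places of a large number field, weighted as for the absolute height. Put $c_v=\log p$ if $v\mid p\infty$ and $c_v=0$ otherwise.

\subsection{Green functions}
Let $G^0_v$ be minus the logarithm of the chordal distance on $\mathbb P^1$. Put $h(x)=\sum_vG_v^0(j(x),\infty)$; this is the Weil height of $j(x)$ up to $O(1)$. Let $\mu_v$ be the Fubini-Study measure if $v\mid\infty$, and the unit mass at the Gauss point otherwise. Let $G_v$ be the Green function on $Y$ for the measure $j^*\mu_v/n_0$ (see \cite{Thuillier} for finite $v$). We normalize it by $\sum_\gamma G_v(x,\gamma y)=G^0_v(j(x),j(y))$. N\'eron's local decomposition of the height pairing gives
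\begin{equation}\label{eq:NT}
\ip xy=\frac{h(x)+h(y)}{n_0}-\sum_vG_v(x,y)\qquad(x\ne y).
\end{equation}
For $v\nmid p\infty$ the curve $Y$ has good reduction and $G_v$ is the intersection multiplicity.

To $x$ and $v$ we attach a disc in the $j$-line, as follows. Here $q$ is the Tate parameter.
\begin{itemize}
\item If $v\nmid p\infty$, or if $v\mid p$ and $|j(x)|_v>1$, take the residue disc of $j(x)$.
\item If $v\mid\infty$ and $|q_x|<e^{-20}$, take $\{|q|<e^{-10}\}$.
\item Otherwise take $\{|j-j(x)|_v<p^{-100}\}$.
\end{itemize}
Let $U_x$ be the component of its preimage containing $x$. If $U_x$ contains a cusp, it is a disc with coordinate $t=q^{1/p^2}$. In the third case with $v\mid\infty$, it is a simply connected domain of diameter $O(p^{-33})$ in the upper half plane. In the third case with $v\mid p$, it is a disc in the deformation space of the reduction, and its points are isomorphic to $x$ modulo $p^{20}$, level structure included. This follows from Hensel's lemma, since the derivative of $[p^2]$ is $p^2$ times a unit. Let $g_x$ be the Green function of $U_x$ with pole $x$, extended by zero.

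\begin{Lemma}\label{lem:green}
We have
\begin{enumerate}
\item $G_v\ge-O(c_v/n_0)$, and so $\ip xy\le O\big((h(x)+h(y)+\log p)/n_0\big)$ for $x\ne y$;
\item $\sum_{\gamma y\ne x}|G_v(x,\gamma y)-g_x(\gamma y)|\ll c_v$;
\item $\ip xx=(\frac16+O(p^{-2}))h(x)+O(\log p)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $v\mid\infty$. Up to $O(1/n_0)$, $G_v$ is the kernel of the inverse of the Laplacian $\mathcal L$ attached to $j^*\mu_v$. This measure is at most a constant times the hyperbolic measure. So Selberg's bound $\lambda_1\ge3/16$ gives $\mathcal L$ an absolute spectral gap $\lambda>0$. The kernel $\mathcal R$ of $(1+\mathcal L)^{-1}$ is nonnegative, and its sum over the Galois group is the corresponding kernel on $\mathbb P^1$. Hence $\|\mathcal R(x,\cdot)\|_2\ll1$, and the iterated kernels satisfy $|\mathcal R^i-1/n_0|\ll(1+\lambda)^{-i}$ for $i\ge2$. In the expansion $\mathcal L^{-1}=\sum_{i\ge1}(\mathcal R^i-1/n_0)$, use positivity for the first $O(\log p)$ terms and this estimate for the others.

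Let $v\mid p$. Above the Gauss point there is one point $\eta_C$ for each cyclic subgroup $C\subset V_2$ of order $p^2$ \cite[Chapter 13]{KM}. A cusp with multiplicative subgroup $C$ retracts to $\eta_C$. For $C$ cyclic of order $p$ or $p^2$, let $f_C$ be $\log|\Delta(E/C)/\Delta(E)|_v$ composed with the retraction onto $\{|j|_v\le1\}$. This modular unit divides a bounded power of $p$, so $f_C\ll\log p$. At a cusp with multiplicative subgroup $C'$ its order in $q$ is $\#(C\cap C')^2/\#C-1$. It follows that for $\#C=p^2$ the Laplacian of $f_C-f_{pC}/p$ is
\[
\pm(1-1/p)\,(n_0\delta_{\eta_C}-j^*\mu_v).
\]
Thus $G_v(\eta_C,y)\ll(\log p)/n_0$ for all $y$. Since $G_v(\cdot,y)$ is superharmonic away from the $\eta_C$, the bound follows.

(2) By (1) and the maximum principle on $U_x$, each difference is at least $-O(c_v/n_0)$. The sum of the differences over all $\gamma$ is $G_v^0(j(x),j(y))$ minus the Green function of the chosen disc in the $j$-line. This is $O(c_v)$. If $j(y)=j(x)$, argue by continuity.

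(3) Since $\sum_\gamma\ip x{\gamma x}=0$, we have $\ip xx=\sum_v\sum_{\gamma\ne1}G_v(x,\gamma x)-2(1-1/n_0)h(x)$. The map $j$ has ramification index $e_b=3,2,p^2$ over $b=0,1728,\infty$, and
\[
\sum_{\gamma\ne1}g_x(\gamma x)=\sum_b(1-1/e_b)\,G^0_v(j(x),b)+O(c_v).
\]
For $v\nmid p\infty$ this is the formula for the different on the smooth model. For $v\mid p\infty$ it holds because $j$ is an isomorphism or a power map on $U_x$, in suitable coordinates. Now use (2) and $\frac23+\frac12+1-2=\frac16$.
\end{proof}

\subsection{Pairs of points}
Let $\Gamma\subset V_2$ be a subgroup of order $p$ or $p^3$, and let $\Xi\subset\SL_2(\Z/p^2)$ be a subgroup fixing $\Gamma$ pointwise. Put
\[
[x,y]=\sum_{\gamma\in\Xi,\ \gamma y\ne x}\ \sum_vG_v(x,\gamma y).
\]

\begin{Proposition}\label{prop:pairs}
Suppose $h(x)$, $h(y)$ and $\log p$ are at most $\hh$. Then either
\begin{enumerate}
\item $[x,y]\le O(\hh/\sqrt{\#\Gamma})$, or
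\item the curves $E_x$ and $E_y$ are linked by an isogeny of degree less than $\#\Gamma$, and $[x,y]\le O(\hh/p+\log p)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Embed $\Gamma$ diagonally in $E_x\times E_y$ using the level structures. Let $m=\lfloor\sqrt{\#\Gamma}/10\rfloor$ and choose a subset $\Pi\subset\Gamma$ of size $m$ containing $0$. The line bundle $\mathcal M=\mathcal O(\Pi)\boxtimes\mathcal O(\Pi)$ has an $m^2$-dimensional space of sections. We evaluate them on $\Gamma\smallsetminus\Pi$.

\smallskip\noindent{\bf Case 1: evaluation is injective.}
A basis of the sections of $\mathcal O(\Pi)$ is given by $f_0=1$ and $f_b(z)=2p^2(\zeta(z-b)-\zeta(z)+\zeta(b))$ for $0\ne b\in\Pi$, where $\zeta$ is the Weierstrass function. For $a\in\Gamma\smallsetminus\Pi$ and $b\ne0$, the value $f_b(a)$ is an Eisenstein series of weight one on $Y$ with integral $q$-expansions. Some $m^2\times m^2$ minor $\Theta$ of the matrix $\big(f_b(a;x)f_{b'}(a;y)\big)$ is nonzero at $(x,y)$. It is a modular form of weight $m(m-1)$ in each variable. Give modular forms the norms induced by $\omega^{12}=j^*\mathcal O(1)$. Then $\log\|\Theta\|_v\le O(m^2c_v)$ everywhere on $Y\times Y$.

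We claim that $\Theta(x,\cdot)$ vanishes to order at least $m^3/5$ at $x$. Let $\mathcal E/\C[[t]]$ be the universal curve near $x$. Let $\mathcal I$ be the ideal in $E_x\times\mathcal E$ of the diagonal of the special fibre. On that diagonal $\mathcal M$ has degree $2m$, and $\mathcal I^i/\mathcal I^{i+1}$ is an iterated extension of $i+1$ trivial bundles. So the sections of $\mathcal I^l\mathcal M$ have colength at most $ml(l+1)$ among those of $\mathcal M$. Their values on $\Gamma\smallsetminus\Pi$ are divisible by $t^l$. The minor therefore has order at least $lm^2-ml(l+1)$. Taking $l=\lfloor m/2\rfloor$ proves the claim.

The form $\Theta(x,\cdot)$ is $\Xi$-invariant and its divisor has degree $O(m^2n_0)$. The Poisson-Jensen formula and Lemma~\ref{lem:green}(1) give
\[
\frac{m^3}5\sum_{\gamma\in\Xi}G_v(\gamma x,y)\le-\log\|\Theta(x,y)\|_v+O(m^2c_v).
\]
By the product formula the right hand sides add up to $O(m^2\hh)$. This gives (1).

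\smallskip\noindent{\bf Case 2: evaluation is not injective.}
Then $\Gamma$ lies on an effective divisor $Z$ in the class of $\mathcal M^2$. We have $Z^2=8m^2<\#\Gamma$. All $\Gamma$-translates of $Z$ contain $\Gamma$. So a component $Z_0$ which is missing from one of them contains at most $Z_0\cdot Z$ points of $\Gamma$. Hence some component $Z_0$ has all its translates in $Z$. Let $\Gamma'\subset\Gamma$ be its stabilizer and $e$ the index of $\Gamma'$. Let $a,b$ be the degrees of its two projections. Then $e(a+b)\le4m$. The number $Z_0^2\le2ab<\#\Gamma'$ is divisible by $\#\Gamma'$, so it is zero. Thus $Z_0$ is a translate of an elliptic curve containing $\Gamma'$. This gives an isogeny $\varphi:E_x\to E_y$ of degree $ab<\#\Gamma$ such that $\varphi(P)=aP'$ for all $(P,P')\in\Gamma'$. Note that
\begin{equation}\label{eq:small}
2(\sqrt{ab}+a)^2<\#\Gamma'.
\end{equation}
We show that a point $y'\in\Xi y$ with $y'\ne x$ cannot be close to $x$.

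Let $v$ be a finite place of good reduction. Suppose $\iota$ is an isomorphism from $x$ to $y'$ modulo an ideal $\mathfrak c$ with $v(\mathfrak c)>v(p^2a)$. Then $\psi=\varphi-a\iota$ kills $\Gamma'$ modulo $\mathfrak c$. Suppose $\psi\ne0$. By \eqref{eq:small} its kernel has degree less than $\#\Gamma'$. So in some residue disc a monic polynomial of some degree $\delta$ vanishes modulo $\mathfrak c$ at the parameters $t_0,\dots,t_\delta$ of $\delta+1$ points of $\Gamma'$. Lagrange interpolation gives $v(\mathfrak c)\le\max_iv\big(\prod_{l\ne i}(t_i-t_l)\big)\le v(p^2)$, a contradiction. So $\psi=0$. Reduction modulo $\mathfrak c$ is injective on $p^2a$-torsion. Hence $\varphi$ kills $E_x[a]$, and $\varphi/a$ is an isomorphism from $x$ to $y'$, which is again a contradiction. Thus $y'\notin U_x$ if $v\mid p$. If $v\nmid p$, then $G_v(x,y')\le-\log|a|_v$, and this term is nonzero for at most $12$ points $y'$.

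Let $v\mid\infty$, and uniformize $Y$ so that $\tau_x$ lies in the standard fundamental domain. Suppose $|\tau_{y'}-\tau_x|<p^{-10}$. Let $\iota$ be the real linear map sending $1,\tau_x$ to $1,\tau_{y'}$. It is within $O(p^{-10}/\operatorname{Im}\tau_x)$ of the identity. The determinant of $\psi=\varphi-a\iota$ on the period lattices is divisible by $\#\Gamma'$, so it vanishes by \eqref{eq:small}. As $\varphi$ is complex linear, this forces $\|\psi\|\ll ap^{-10}/\operatorname{Im}\tau_x$. Hence $\psi$ kills $1$ and $\tau_x$, and $y'=x$. So in fact $|\tau_{y'}-\tau_x|\ge p^{-10}$.

By Lemma~\ref{lem:green}(2), the places at which $U_x$ contains no cusp therefore contribute $O(\log p)$ to $[x,y]$.

Suppose finally that $U_x$ contains a cusp, whose stabilizer in $\Xi$ has order $w\mid p^2$. The points of $\Xi y$ in $U_x$ form at most one orbit of this stabilizer. If $x\notin\Xi y$, their values of $g_x$ add up to at most
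\[
-\log|t_x^w-t_{y'}^w|_v+O(c_v)\le-(w/p^2)\log|q_x|_v+\log^+|1/ab|_v+O(c_v).
\]
For $v\mid\infty$ the inequality follows from the separation just proved. For finite $v$, the isogeny $\varphi$ shows that either $|t_x|\ne|t_{y'}|$, or $t_{y'}/t_x$ is a root of unity of order dividing $p^2ab$. If $x\in\Xi y$ the same final bound is immediate.

Fix $P\in\Gamma$ of order $p$. We have $w\le p$ unless $P$ lies in the multiplicative subgroup at $v$. In that case $E_x/\langle P\rangle$ has Tate parameter $q_x^p$. This curve has height $O(\hh)$, so the sum of $-\log|q_x|_v$ over such places is $O(\hh/p)$. Summing over $v$ gives (2).
\end{proof}

\section{Points of low degree on modular curves}\label{sec:low}

\subsection{Statement}
By a \emph{$p$-class} we mean a class of non-CM elliptic curves over $\overline\Q$ under isogenies of $p$-power degree. For isogenous $p$-classes let $n(c,c')$ be the degree of the cyclic prime-to-$p$ isogeny between them, and otherwise put $n(c,c')=\infty$.

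We normalize $E/k$ as in \cite{Elkies}. For $\ell\ne p$, the conjugates of $E$ isogenous to $E$ project to a finite subset of the $\ell$-isogeny tree. This subset has a central vertex or a central edge, which $\Gal(k)$ fixes pointwise. Call $E$ \emph{central} if it lies on this centre for all $\ell\ne p$. This can be arranged by a $k$-isogeny of degree prime to $p$. The $p$-classes of the conjugates isogenous to a given conjugate then correspond bijectively, via $n(c,c')$, to a set $\cN$ of squarefree integers. Modulo squares, $\cN$ is a group of order at most $d$.

For $g\in\GL_2(\Q_p)$ put $\nu(g)=|\det g|_p^{-1}$. We use the following lattices $\Lambda\subset M$. Here $\pi$ generates $\pp$, and $\theta\in M$ is diagonal and nonzero modulo $p$.
\begin{center}\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c||c|c|c|c|c|}\hline
type&(a)&(b)&(c)&(d)&(d$'$)\\\hline
$\Lambda$&$M\diag(p,1)$&$pM$&$\Z_p\pi+\pp^2$&$\sm{p\Z_p}{p\Z_p}{p^2\Z_p}{\Z_p}$&$\Z_pp\theta+\pp^3$\\\hline
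$(N,r)$&$(p,1)$&$(p^2,1)$&$(p,p^2)$&$(p,p^2)$&$(p^2,p^2)$ or $(p^3,1)$\\\hline
$I=N^2r$&$p^2$&$p^4$&$p^4$&$p^4$&$p^6$\\\hline
\end{tabular}
\end{center}
Each has the form $\Lambda=\varpi R$ with $\nu(\varpi)=N$. Either $R$ is a maximal order and $r=1$, or $R$ is one of $\Z_p+\pp$ and $\sm{\Z_p}{\Z_p}{p^2\Z_p}{\Z_p}$ and $r=p^2$. The group $K=(1+\Lambda)\cap\GL_2(\Z_p)$ contains $1+p^2M$ and has index $\asymp I$.

\begin{Proposition}\label{prop:low}
Fix $0<\eps<1/10$. Let $E$ be a central non-CM curve over a field $k$ of degree $d$, and put $\hh=h(E)+\log p$. Let $s$ be the number of embeddings $\sigma$ of $k$ for which $E^\sigma$ lies in the $p$-class of $E$. Suppose the Galois image lies in $K$ and that one of the following holds.
\begin{enumerate}
\item[(a)] $K$ has type (a) and $d\ll p^{1/2-\eps}$.
\item[(b)] $K$ has type (b) and $d\ll p^{4/3-\eps}$.
\item[(c)] $K$ has type (c), $d\ll p^{4/3-\eps}$, $s\ll p^{1/3-\eps}$ and $\hh\gg sp^\eps$.
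\item[(d)] $K$ has type (d), the inequalities in (c) hold, and the image of $\Gal(k(\mu_p))$ lies in a group $K_1$ of type (d$'$).
\end{enumerate}
Then $p$ is bounded in terms of $\eps$.
\end{Proposition}

The proof occupies the rest of this section.

\subsection{Divisors and Hecke operators}
Let $\cP$ be the set of pairs $(E',\iota)$, with $E'/\overline\Q$ non-CM and $\iota:\Q_p^2\simeq V_pE'$, up to quasi-isogeny of $p$-power degree. The group $\GL_2(\Q_p)$ acts on $\cP$ and its orbits are the $p$-classes. The quotient $\cP/K$ is the set of non-cuspidal non-CM points of the modular curve $X_K/\Q$, which may be geometrically disconnected. Give $\cP$ the invariant measure for which each point of $X(1)$ has mass $1$.

We regard a Galois invariant divisor $A$ on $X_K$ as a $K$-invariant function on $\cP$. Put $\|A\|=\int|A|$, and $A_\sharp(c)=\int_c|A|$ for a $p$-class $c$. Let $\ip A{A'}$ be the sum of the N\'eron-Tate pairings on the components of $X_K$, multiplied by the mass of a point. This form is positive semidefinite, independent of $K$ and invariant under $\GL_2(\Q_p)$. A Galois invariant divisor has the same degree on all components. So if $A,A'\ge0$ have level $p^2$ and are supported on points of height at most $h'\ll\hh$, Lemma~\ref{lem:green} gives
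\begin{equation}\label{eq:mumford}
\ip A{A'}\le\big(h'/6+O(\hh/p^2+\log p)\big)\int AA'+O\big(\hh\|A\|\|A'\|\big).
\end{equation}
Isogenies of degree $p^{O(1)}$ preserve the bound $O(\hh)$ for the height.

For $p\nmid n$ let $T_n$ be the Hecke operator which sums over the isogenies of degree $n$ into a curve, and let $[n]$ be the diamond operator. Thus $T_\ell T_n=T_{\ell n}+\ell[\ell]T_{n/\ell}$. All Hecke indices below are prime to $p$.

Put $z=\log p/\log\log p$, and let $\sum^\flat$ denote a sum over integers with no prime factor $\le z$. There is a set of $O(\log p)$ primes such that each $n\in\cN$ is determined by which of them divide it. Hence, for fixed $\sigma>0$, Mertens' theorem gives
\begin{equation}\label{eq:N}
\sum_{n\in\cN}n^{-\sigma}=p^{o(1)},\qquad \sideset{}{^\flat}\sum_{1<n\in\cN}2^{\omega(n)}/n=o(1).
\end{equation}

Let $D$ be the reduced divisor on $X_K$ formed by the conjugates of the point given by $E$. Then $\|D\|\ll d/I$ and $D_\sharp\ll s/I$. In case (d) let $D_1\le D$ be the corresponding divisor on $X_{K_1}$. It satisfies the same bounds for type (d$'$), with $pd$ and $ps$ in place of $d$ and $s$. In the other cases put $K_1=K$ and $D_1=D$.

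\subsection{The lower bound}

\begin{Lemma}\label{lem:lower}
We have $\hh\gg p^\eps$ and $\ip{D_1}{D_1}\ge(\frac16-o(1))\,\hh\|D_1\|$.
\end{Lemma}

\begin{proof}
Let $d'$ be the number of points of $D_1$ on one geometric component of $X_{K_1}$. Let $s'$ be the largest number of these in a single $p$-class. Let $\Xi$ be the subgroup of elements of determinant $1$ in $K_1$ modulo $p^2$. Fix a point $x\in Y$ above $D_1$ and sum $\ip xy$ over the points $y\in Y$ above $D_1$. By \eqref{eq:NT}, Lemma~\ref{lem:green}(3), Proposition~\ref{prop:pairs} and \eqref{eq:N},
\[
\frac{\ip{D_1}{D_1}}{\|D_1\|}\ge\frac\hh6-O\Big(\frac{d'\hh}{\sqrt{\#\Gamma}}+s'p^{o(1)}\Big(\frac\hh p+\log p\Big)\Big).
\]
We use the bound $\#E(k)_{\rm tors}\ll d\max(1,h_F(E),\log d)$ of \cite{David,GR25}, where $h_F$ is the Faltings height.

In case (a) take $\#\Gamma=p$; here $s'\le d'\le d$ and $\hh\gg p/d$. In cases (b) and (c) take $\#\Gamma=p$; here $\mu_p\subset k$, so $s'\le d'\ll d/p$. In case (b) we have $\hh\gg p^2/d$, and in cases (c) and (d) we have $s'\le s\ll\hh p^{-\eps}$. In case (d) with $p\nmid\tr\theta$, take $\Gamma=\Gamma_3$; here $d'\le d$. In case (d) with $p\mid\tr\theta$, take $\#\Gamma=p$; here $\mu_{p^2}\subset k(\mu_p)$, so $d'\le d/p$. In every case the error is $o(\hh)$.
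\end{proof}

\subsection{Operators which nearly kill $D$}
Let $W(x)=e^{-2\pi x}$, and give $\GL_2(\Z_p)$ volume $1$. For a Schwartz function $\Phi$ on $M_2(\Q_p)$ and $X>0$ put
\[
Z_X(\Phi)=\sum_{p\nmid n}\int_{\GL_2(\Q_p)}\Phi(g)\,\frac{W(n\nu(g)/X)}{n\nu(g)}\,T_n\,g\;dg .
\]
Define $Z^*_X(\Phi)$ in the same way, using the adjoints $T_n^*$ and $g^{-1}$. Terms with $n\nu(g)>X(\log p)^2$ are negligible in all our estimates, and we discard them without comment.

Let $\widehat\Phi$ be the Fourier transform for the trace pairing. For every Galois invariant divisor $A$,
\begin{equation}\label{eq:kato}
Z_X(\Phi)A\ \text{ and }\ Z^*_{1/X}(\widehat\Phi)A\ \text{ have the same class in the Jacobian tensored with $\C$.}
\end{equation}
Indeed, Kato \cite[Corollary 14.3]{Kato} proves that $A_f(\Q)$ is finite when $L(f,1)\ne0$. So the class of $A$ involves only representations generated by weight two newforms $f$ with $L(f,1)=0$. On such a representation consider $\mathcal Z(w)=\sum_n\int\Phi(g)(n\nu(g))^{-w}T_ng\,dg$. By \cite{GJ}, this is an entire multiple of $L(f,w)$. Moreover $(2\pi)^{-w}\Gamma(w)\mathcal Z(w)$ is the negative of the corresponding expression formed with $\widehat\Phi$, the adjoint operators and $2-w$. Shifting the contour in $\frac1{2\pi i}\int\mathcal Z(1+w)\Gamma(w)(X/2\pi)^w\,dw$ gives $Z_X(\Phi)-Z^*_{1/X}(\widehat\Phi)=\mathcal Z(1)=0$.

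Put $\Phi=\mathbf 1_{1+\Lambda}/\vol K$ and $L_X=Z_X(\Phi)$. On divisors of level $K$, the operator $L_X$ is $\sum_nW(n/X)T_n/n$ plus nonnegative terms with $\nu(g)\ge p$. The latter occur only for types (a) and (d).

\begin{Lemma}\label{lem:afe}
Let $B=[a]T_tB_1$, where $t=p^{o(1)}$ and either $B_1=\sum_{z<\ell\le b}T_\ell/\ell$, summed over primes, or $B_1=1$ and $b=1$. Suppose $b\le p$ and $1\le X\le Np^{3/2}$. Then
\[
|\ip{BL_XD}D|\le p^{o(1)}\hh\|D\|\left(\frac{bd}X+\frac sN+\frac{X^{1/2}}{N^{3/2}}\Big(s+\frac dr\Big)^{1/2}\Big(s+\frac{b^2d}r\Big)^{1/2}\right).
\]
The last term may be omitted if $r=1$. The same holds for $D_1$ and type (d$'$), with $pd$ and $ps$ in place of $d$ and $s$.
\end{Lemma}

\begin{proof}
Let $D'=B^*D$, so that $\|D'\|\le p^{o(1)}b\|D\|$. We first note that
\begin{equation}\label{eq:count}
\sum_{c,c'}\frac{D_\sharp(c)D'_\sharp(c')}{n(c,c')}+\sum_cD'_\sharp(c)^2\le p^{o(1)}\frac sI\|D\|.
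\end{equation}
The factor $[a]T_t$ costs at most $p^{o(1)}$. For the first sum, $T_\ell$ multiplies the function $1/n(c,\cdot)$ by $\ell+1$ where $\ell\mid n(c,\cdot)$, and by $1+1/\ell$ elsewhere. For the second, let $c,c'$ be $p$-classes meeting $D$. Then $T_\ell c$ and $T_\ell c'$ meet only if $c=c'$. For $\ell\ne\ell'$, the sets $T_\ell c$ and $T_{\ell'}c'$ meet only if $n(c,c')=\ell\ell'$, and then in a single class. So \eqref{eq:count} follows from \eqref{eq:N}.

Let $\Phi_0=\mathbf 1_\Lambda/\vol K$. Then $\widehat\Phi_0=|\widehat\Phi|$ is $O(1)$ times the indicator function of the dual lattice $R^\vee\varpi^{-1}$. On this lattice $\nu\ge1/Nr$. Put $A=Z^*_{1/X}(\widehat\Phi)D$ and $A_0=Z^*_{1/X}(\widehat\Phi_0)D$, so that $|A|\le A_0$ pointwise. Apply \eqref{eq:mumford} to $D'$ and the nonnegative divisors $A_0\pm\operatorname{Re}A$ and $A_0\pm\operatorname{Im}A$. Using \eqref{eq:kato} for both $\Phi$ and $\Phi_0$, we obtain
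\[
|\ip{L_XD}{D'}|\ll\hh\|A_0\|\|D'\|+\hh\int A_0D'+|\ip{Z_X(\Phi_0)D}{D'}|.
\]
These three terms give the three terms of the lemma.

First, the multiplicative Haar measure is $\asymp\nu^2$ times the additive one. So the part of the dual lattice with a given value of $\nu$ has measure $O(\nu^2I)$. Hence $\|A_0\|\le p^{o(1)}(I/X)\|D\|\le p^{o(1)}d/X$.

Second, the kernel of $Z^*_{1/X}(\widehat\Phi_0)$ between two classes $c,c'$ is $O(Nr/n(c,c'))$. So \eqref{eq:count} gives $\int A_0D'\le p^{o(1)}(s/N)\|D\|$.

Third, let $e_R$ denote averaging over $R^\times$. The operator $Z_X(\Phi_0)$ is translation by $\varpi$ followed by an operator which is invariant under $R^\times$ on both sides. If $r=1$ it factors through a curve of genus zero, and the term vanishes. Let $r=p^2$. Only the $g\in R$ with $\nu(g)\in\{1,p\}$ matter, and these sets have measure $O(\nu(g)/r)$. The normal operator $T_n$ has norm at most $n^{1/2+o(1)}$ by the Weil bound. Writing $|\cdot|_{\rm NT}$ for the N\'eron-Tate norm, we get
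\[
|\ip{Z_X(\Phi_0)D}{D'}|\le p^{o(1)}\frac I{Nr}\Big(\frac XN\Big)^{1/2}|e_R(D\varpi)|_{\rm NT}\,|e_RD'|_{\rm NT}.
\]
For a divisor $A'\ge0$ we have $e_RA'\ll rA'_\sharp(c)$ on $c$. So \eqref{eq:mumford} gives
\[
|e_RA'|_{\rm NT}^2\ll\hh\Big(r\sum_cA'_\sharp(c)^2+\|A'\|^2\Big).
\]
By \eqref{eq:count} this is at most $p^{o(1)}\hh\|D\|N^{-2}(s+b^2d/r)$ for $A'=D'$. The same bound with $b=1$ holds for $A'=D\varpi$.
\end{proof}

Let $L^\flat_X$ be $L_X$ with the sum over $n$ replaced by $\sum^\flat$. Removing the Euler factors at the primes $\le z$ expresses it as a combination of $p^{o(1)}$ operators $[a]T_tL_{X/ta^2}$, with $t,a\le p^{o(1)}$ and bounded coefficients. Set
\[
u=I^{1/3},\qquad \cH=\hh\|D\|,\qquad B_1=\sum_{z<\ell\le u^{1/2}}T_\ell/\ell .
\]
Let $X_1=pu$ in case (d), and $X_1=u$ otherwise. In every case $d\ll up^{-\eps}$. Substituting the hypotheses into Lemma~\ref{lem:afe} gives
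\begin{align}
\ip{[a]L^\flat_XD}D&\ll p^{-\eps/3}\cH&&\text{for }u\le X\le pu,\label{eq:A}\\
\ip{B_1L^\flat_XD}D&\ll p^{-\eps/3}\cH&&\text{for }X=u^{3/2},\label{eq:B}\\
\ip{L^\flat_XD_1}{D_1}&\ll p^{-\eps/3}\hh\|D_1\|&&\text{for }X=X_1p^{-\eps/2}.\label{eq:C}
\end{align}
In \eqref{eq:C} the operator is the one attached to $K_1$.

\subsection{The upper bound}
Let $F=\ip DD$. By \eqref{eq:mumford}, $F\le(\frac16+o(1))\cH$. Let $\mathcal T$ be a nonnegative combination of Hecke correspondences of level $K$. Write $m(\mathcal T)$ for the multiplicity of the closed point $D$ in $\mathcal TD$. For a suitable absolute constant $C$, inequality \eqref{eq:mumford} applied to $\mathcal TD-m(\mathcal T)D$ and $D$ shows that
\[
J(\mathcal T):=m(\mathcal T)F+C\deg(\mathcal T)\|D\|\cH-\ip{\mathcal TD}D\ \ge0 .
\]
The function $J$ is linear in $\mathcal T$.

We have $m(T_n)\le1$, and $m(T_n)=0$ unless the squarefree part of $n$ lies in $\cN$. So \eqref{eq:N} gives
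\begin{equation}\label{eq:m}
\sideset{}{^\flat}\sum_{n>1}\omega(n)\,m(T_n)/n=o(1).
\end{equation}
For the operators $\mathcal T$ in the next proof, the terms with $\nu(g)\ge p$ have kernel at most $p^{o(1)}I/(p\,n(c,c'))$. They contribute at most $p^{o(1)}s/p=o(1)$ to $m(\mathcal T)$.

\begin{Lemma}\label{lem:upper}
$\displaystyle\sideset{}{^\flat}\sum_{1<n\le X_1}J(T_n)/n\le\big(\sqrt{\log2}+o(1)\big)\cH/6$.
\end{Lemma}

\begin{proof}
We divide the integers $n$ into three ranges.

\emph{The range $u<n\le X_1$.} This occurs only in case (d). The operator $\mathcal T=L^\flat_{X_1}-L^\flat_u$ is nonnegative, and it contains each of these $T_n/n$ with coefficient $\gg1$. We have $m(\mathcal T)=o(1)$ and $\deg(\mathcal T)\|D\|\le p^{o(1)}X_1d/I=o(1)$. So $J(\mathcal T)=o(\cH)$ by \eqref{eq:A}.

\emph{Integers $n\le u$ with a prime factor $\le u^{1/2}$.} Let $X=u^{3/2}$ and
\[
\mathcal T=B_1L^\flat_X-\sum_{z<\ell\le u^{1/2}}\frac{[\ell]}\ell L^\flat_{X/\ell}.
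\]
By the Hecke relation, this is $\sum_\ell\sum^\flat_nW(n/X)T_{\ell n}/\ell n$ plus nonnegative terms with $\nu(g)\ge p$. So it contains each $T_n/n$ in the present range with coefficient $\gg1$. We have $m(\mathcal T)=o(1)$ by \eqref{eq:m}, and $\deg(\mathcal T)\|D\|\le p^{o(1)}u^2d/I=o(1)$. So $J(\mathcal T)=o(\cH)$ by \eqref{eq:A} and \eqref{eq:B}.

\emph{Primes $u^{1/2}<\ell\le u$.} Let $B=\sum_\ell T_\ell/\ell$. Then $J(B)=-\ip{BD}D+o(\cH)$. Since $\cN$ consists of squarefree integers, \eqref{eq:N} gives
\[
m(B^*B)\le\sum_\ell\frac{\ell+1}{\ell^2}+\sum_{\ell\ell'\in\cN}\frac1{\ell\ell'}=\log2+o(1).
\]
Also $\deg(B^*B)\|D\|\ll u^2d/I=o(1)$. So $J(B^*B)\ge0$ gives $\ip{BD}{BD}\le F\log2+o(\cH)$. By Cauchy-Schwarz, $J(B)\le F\sqrt{\log2}+o(\cH)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:low}]
Let $\kappa=\|D_1\|/\|D\|$. The average of $D_1$ over $K$ is $\kappa D$. Applying \eqref{eq:mumford} to $T_nD_1$ and $D-D_1$ gives
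\begin{align*}
\ip{T_nD_1}{D_1}&=\kappa\ip{T_nD}D-\ip{T_nD_1}{D-D_1}\\
&\ge-\kappa J(T_n)-O\big(\kappa\cH\,(m(T_n)+\deg(T_n)\|D\|)\big).
\end{align*}
Up to negligible terms, the operator in \eqref{eq:C} is $\sum^\flat_{n\le X_1}W(n/X)T_n/n$. Isolate the term $n=1$ and use \eqref{eq:m} and Lemma~\ref{lem:upper}. This gives
\[
\ip{D_1}{D_1}\le\big(\sqrt{\log2}+o(1)\big)\,\hh\|D_1\|/6 .
\]
Since $\log2<1$, this contradicts Lemma~\ref{lem:lower} when $p$ is large.
\end{proof}

\section{Proofs of the theorems}

We need one more lower bound for the height.

\begin{Lemma}\label{lem:period}
Let $E$ be a non-CM curve over a field of degree $d$ whose Galois image lies in an order of index $p^3$ in $M$. Then $p^{3/2}\ll d\,(h(E)+\log dp)$.
\end{Lemma}

\begin{proof}
At a complex embedding let $\Omega=\Z+\Z\tau$ be the period lattice, with $\tau$ reduced. Put $y=\operatorname{Im}\tau\ll d(h(E)+1)$. Identify $\End(\Omega)$ with $\Omega^2$ by $\gamma\mapsto(\gamma1,\gamma\tau)$. The order defines a Galois stable sublattice of index $p^3$ containing $\omega=(1,\tau)$. It corresponds to an isogeny $A\to E^2$ of degree $p^3$ over the same field. Pull back to $A$ the product polarization with degrees $\lceil y^2\rceil$ and $1$. Then $\deg A\gg p^3y^2$ and $\|\omega\|^2\ll y$. As $E$ has no CM, $\omega$ is tangent to no proper abelian subvariety. For such a period, \cite[Th\'eor\`eme 1.3]{GR14} states that
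\[
(\deg A)^{1/2}\ll d\,\|\omega\|^2\max\big(1,h_F(A),\log(d\|\omega\|^2)\big).
\]
Since $h_F(A)\le2h_F(E)+O(\log p)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:allS}]
After changing $\eps$, we may assume that $d\ll p^{4/3-\eps}$ and that $p$ is large. Suppose $\Sha^1(k,E[p^n];S)\ne0$. We must prove the conclusions of Theorem~\ref{thm:allS}, and that $S$ contains every place above $p$. As in Section~\ref{sec:groups}, we pass to an extension of degree at most $6$ so that the image $G$ is in the diagonal case or the pro-$p$ case.

\smallskip\noindent{\bf CM curves.}
Suppose $E$ has CM by an order of conductor $f$. If $p\mid f$, then $[\Q(j):\Q]\gg p$. So \cite[Theorem 1.2(1)]{CL} gives $d\gg p^2$ unless $p\nmid f$ and $p$ ramifies in the CM field. In that case it gives $[k:\Q(j)]\ge(p-1)/2$, so the ring class field has degree less than $p$. Over this field $E$ has a model, and the two characters on the semisimplification of its $p$-torsion agree. Over $k$ they agree up to sign, so Ranieri's list gives (1) and puts us in the pro-$p$ case. Statements (2) and (3) are now clear. We have $G\subset1+\Z_p\pi+\pp^2$, where $\pi$ is a uniformizer of the CM order at $p$. By Lemma~\ref{lem:ss}, $S$ contains every place above $p$.

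\smallskip\noindent{\bf Reduction to types (c) and (d).}
From now on $E$ has no CM, and we may assume it is central. In the pro-$p$ case we apply Lemma~\ref{lem:prop}. If $\pi$ can be chosen not to generate $\pp$, then $G$ is trivial modulo $p$ on $T$ or on $\pp T$. This is excluded by Proposition~\ref{prop:low}(b). So $G$ lies in a group of type (c) and not in $1+\pp^2$.

In the diagonal case we apply Lemma~\ref{lem:diag}. After a $p$-isogeny over $k$ we have $b\ge1$ and $c\ge2$. Then $G$ lies in the group of type (d), and the image $P$ of $\Gal(k(\mu_p))$ lies in a group of type (d$'$). In both cases let $P$ denote the Sylow pro-$p$ subgroup of $G$.

\smallskip\noindent{\bf Descent to a smaller field.}
The conjugates of $E$ in its $p$-class form a finite subset of the $p$-isogeny tree. Let $E_0$ be a vertex on its centre, defined over $k_0=\Q(j(E_0))$. Then $k_0\subset k$ and $s\le2[k:k_0]$. Let $\widetilde G$ be the group generated by $-1$ and the image of $\Gal(k_0)$ on $V_pE_0=V_pE$. It contains $\pm G$ with index at most $d$.

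The group $\pm G$ fixes a nonzero vector or covector of $E_0[p]$ up to sign. As $d<(p^2-1)/2$, the image of $\widetilde G$ on $E_0[p]$ does not contain $\SL_2(\F_p)$. So the Sylow pro-$p$ subgroup $\widetilde P$ of $\widetilde G$ is normal. Suppose $\widetilde P\ne P$. Then $\pm G\widetilde P$ fixes a subfield of $k$ of degree at most $d/p$. Since $\widetilde P$ acts trivially on the semisimplification of $E_0[p]$, some curve isogenous to $E_0$ has a point of order $p$ over an extension of degree at most $2$ of this subfield. This contradicts Proposition~\ref{prop:low}(a). So $\widetilde P=P$.

It follows that $\widetilde G$ has a subgroup $\widetilde G_0$ of index at most $2$ which is generated by $P$ and diagonal matrices of order dividing $p-1$, and these are scalar for type (c). To see this for type (d), take a complement to $P$ containing $\tau$. Its projective image has an element of order greater than $6$, so it is cyclic or dihedral. For type (c), the lattices stable under $G$ are the $\pp^iT$, so $\widetilde G$ lies in the Iwahori subgroup. It preserves the line $\F_p\pi\subset\pp/\pp^2$, so its two diagonal characters modulo $p$ agree up to sign.

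Let $k_1$ be the extension of $k_0$ of degree at most $2$ fixed by $\widetilde G_0$. This group lies in $\Z_p+\Z_p\pi+\pp^2$ or in $\sm{\Z_p}{p\Z_p}{p^2\Z_p}{\Z_p}$. Both are orders of index $p^3$ in $M$. In particular $E$ has a model over $k_1$, and Lemma~\ref{lem:period} gives
\[
\hh\gg p^{3/2}/[k_1:\Q]\gg sp^{3/2}/d\gg sp^{1/6}.
\]
If $[k_1:\Q]\gg p$, then $s\ll p^{1/3-\eps}$, and Proposition~\ref{prop:low}(c) or (d) bounds $p$. So we may assume $[k_1:\Q]<c_0p$, for an absolute constant $c_0$ as small as we like.

\smallskip\noindent{\bf Ramification at $p$.}
Let $v$ be a place of $k_1$ above $p$, with ramification index $e<c_0p$.

Consider type (d). If $v$ is potentially ordinary or potentially multiplicative, wild inertia lies in $P$ and acts with eigenvalues $1$ and the cyclotomic character. Then $p\mid e$ by Lemma~\ref{lem:diag}(2). Suppose $v$ is potentially supersingular. The image of tame inertia is cyclic of order dividing $p-1$, so a subgroup of inertia of index at most $p(p-1)$ lies in $1+\pp^3$. Then \eqref{eq:ss} gives $e\gg p$. Both conclusions are impossible, so type (d) does not occur.

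Consider type (c). Over $k_1$ the two diagonal characters modulo $p$ are equal, which gives (3). If $v$ is potentially ordinary or potentially multiplicative, then on inertia their ratio is the cyclotomic character or its inverse, up to a character of order dividing $12$. This forces $p-1\mid12e$, which is impossible. So (2) holds. The image modulo $p$ over the original field has order $p$ or $2p$, which gives (1). Finally, Lemma~\ref{lem:ss} shows that $S$ contains every place above $p$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Diagonal case}
Group theory alone cannot exclude this case, even if the determinant is surjective. Let $G$ consist of the matrices congruent modulo $p^2$ to some $\diag(1,\lambda)\sm{1+pt}0{pc}{1+pt}$ with $\lambda^{p-1}=1$. The cocycle $\xi=pte_1$ satisfies $\xi(g)\in(g-1)V_2$ for every $g$. If it were the coboundary of a vector, the scalars would force that vector to be $e_1$ modulo $p$. But $u^-(p)$ moves such a vector, while $\xi(u^-(p))=0$. So $\HH^1_*(G,V_2)\ne0$.

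\subsection{Ramified CM case}
Take $p\equiv3\bmod4$ and the maximal order of $\Q(\sqrt{-p})$. By \cite[Theorem 1.2(2)]{CL} there is a CM curve with $\Sha^1(k,E[p^2];S)\ne0$ for some $S$, over a field of degree $h(-p)(p-1)/2\ll p^{3/2}\log p$. These curves have the three properties in Theorem~\ref{thm:allS}. So a bound valid for all $S$ cannot have exponent less than $2/3$. By Lemma~\ref{lem:ss}, for large $p$ their nonzero classes are nontrivial at every place above $p$.

\begin{thebibliography}{PRV14}
\bibitem[AP25]{AP} J. Alessandr\`i and L. Paladino, \emph{On the Hasse principle for divisibility in elliptic curves}, arXiv:2511.02078.
\bibitem[BP11]{BP} Yu. Bilu and P. Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. 173 (2011), 569--584.
\bibitem[Cas62]{Cassels} J. W. S. Cassels, \emph{Arithmetic on curves of genus 1. III}, Proc. London Math. Soc. 12 (1962), 259--296.
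\bibitem[\c{C}S15]{CS} M. \c{C}iperiani and J. Stix, \emph{Weil-Ch\^atelet divisible elements in Tate-Shafarevich groups II}, J. Reine Angew. Math. 700 (2015), 175--207.
\bibitem[Cre16]{Creutz} B. Creutz, \emph{On the local-global principle for divisibility in the cohomology of elliptic curves}, Math. Res. Lett. 23 (2016), 377--387.
\bibitem[CL22]{CL} B. Creutz and S. Lu, \emph{The local-global principle for divisibility in CM elliptic curves}, arXiv:2201.11839.
\bibitem[Dav97]{David} S. David, \emph{Points de petite hauteur sur les courbes elliptiques}, J. Number Theory 64 (1997), 104--129.
\bibitem[DZ01]{DZ} R. Dvornicich and U. Zannier, \emph{Local-global divisibility of rational points in some commutative algebraic groups}, Bull. Soc. Math. France 129 (2001), 317--338.
\bibitem[Elk04]{Elkies} N. Elkies, \emph{On elliptic $K$-curves}, in Modular curves and abelian varieties, Progr. Math. 224 (2004), 81--91.
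\bibitem[GR14]{GR14} \'E. Gaudron and G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. 89 (2014), 343--403.
\bibitem[GR25]{GR25} \'E. Gaudron and G. R\'emond, \emph{Nombre de petits points sur une vari\'et\'e ab\'elienne}, J. Inst. Math. Jussieu (2025).
\bibitem[GJ72]{GJ} R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, Springer, 1972.
\bibitem[GK09]{GSK} J. Gonz\'alez-S\'anchez and B. Klopsch, \emph{Analytic pro-$p$ groups of small dimensions}, J. Group Theory 12 (2009), 711--734.
\bibitem[Kat04]{Kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004), 117--290.
\bibitem[KM85]{KM} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies 108, Princeton, 1985.
\bibitem[Lau91]{Laurent} M. Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque 198--200 (1991), 209--230.
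\bibitem[Mer96]{Merel} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996), 437--449.
\bibitem[Mum65]{Mumford} D. Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. 87 (1965), 1007--1016.
\bibitem[PRV12]{PRV1} L. Paladino, G. Ranieri and E. Viada, \emph{On local-global divisibility by $p^n$ in elliptic curves}, Bull. Lond. Math. Soc. 44 (2012), 789--802.
\bibitem[PRV14]{PRV2} L. Paladino, G. Ranieri and E. Viada, \emph{On the minimal set for counterexamples to the local-global principle}, J. Algebra 415 (2014), 290--304.
\bibitem[Par18]{Parent} P. Parent, \emph{Heights on squares of modular curves}, with an appendix by P. Autissier, Algebra Number Theory 12 (2018), 2065--2122.
\bibitem[Phi86]{Philippon} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986), 355--383.
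\bibitem[Ran18]{Ranieri} G. Ranieri, \emph{Counterexamples to the local-global divisibility over elliptic curves}, Ann. Mat. Pura Appl. 197 (2018), 1215--1225; arXiv:1705.01880.
\bibitem[Thu05]{Thuillier} A. Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne}, thesis, Universit\'e de Rennes 1, 2005.
\end{thebibliography}
\end{document}
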